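\documentclass[12pt]{amsart}

\usepackage{fullpage}
\usepackage{amssymb}
\usepackage{hyperref}

\title{Local rings and Milnor K-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{19D45, 13N15, 13A18}
\keywords{Milnor K-theory, local rings, logarithmic differentials, anabelian geometry}

\newcommand{\KM}{\operatorname{K}^{\mathrm{M}}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\Zbb}{\mathbb{Z}}
\newcommand{\Qbb}{\mathbb{Q}}
\newcommand{\Cbb}{\mathbb{C}}
\newcommand{\Fbb}{\mathbb{F}}
\newcommand{\Pbb}{\mathbb{P}}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\mfrak}{\mathfrak{m}}
\newcommand{\qfrak}{\mathfrak{q}}
\newcommand{\smin}{\smallsetminus}
\renewcommand{\phi}{\varphi}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
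\newtheorem{fact}[theorem]{Fact}
\newtheorem*{maintheorem*}{Main Theorem}

\begin{document}

\begin{abstract}
We prove that a Noetherian local ring with infinite residue field is determined by its Milnor K-theory, provided that it has two independent derivations.
The ring may be singular, non-reduced, or of mixed characteristic.
The result applies to all Noetherian local $\Cbb$-algebras, and to the local rings with infinite residue field of smooth schemes of relative dimension at least two over any Noetherian base.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $A$ be a commutative local ring with infinite residue field.
Its Milnor K-theory is the graded ring
\[ \KM_*(A) := \frac{\operatorname{T}_*(A^\times)}{\langle x \otimes y \mid x, y \in A^\times,\ x+y=1 \rangle}, \]
where $\operatorname{T}_*$ is the tensor algebra over $\Zbb$.
Addition enters this definition only through the relations, and one would like to know whether it can be recovered from them.

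For fields there is a good deal of work on this question.
Bogomolov--Tschinkel~\cite{BT09} and Cadoret--Pirutka~\cite{CP} treated function fields.
Topaz~\cite{Top} removed all finiteness assumptions, recovering the perfect closure of any field of absolute transcendence degree at least five from its rational Milnor K-theory.
More recently, function fields of dimension at least two over algebraically closed fields were reconstructed from Milnor K-theory modulo a prime, both away from the characteristic~\cite{OA1} and at the characteristic~\cite{OA2}.
These results are birational.
They say nothing about singularities or nilpotents, and their proofs pass through a geometry over a subfield, which a ring such as $\Zbb/p^2[x,y]_{(p)}$ does not have.

Here we pass from fields to local rings.
Say that $A$ \emph{has two independent derivations} if there are a faithfully flat local $A$-algebra $R$, derivations $D_1, D_2 : A \to R$, and elements $a_1, a_2 \in A$ such that $\det(D_i a_j)$ is a unit of $R$.

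\begin{maintheorem*}
Let $A$ and $B$ be Noetherian local rings with infinite residue fields, each having two independent derivations.
If $\KM_*(A) \cong \KM_*(B)$ as graded rings, then $A \cong B$.
If $A$ and $B$ contain $\Qbb$, it suffices to have an isomorphism after tensoring with $\Qbb$.
If they are killed by an integer $N \geq 1$, it suffices to have one modulo $N$.
\end{maintheorem*}

Theorem~\ref{thm:main} is a functorial form of this statement, and uses only the pairs of elements of degree one whose product vanishes.
Since $\KM_n(A)$ agrees with Quillen's $\operatorname{K}_n(A)$ for $n \le 2$~\cite{NS}, either theory can be used.
A version for schemes is given in Theorem~\ref{thm:schemes}.

The condition on derivations holds widely (Proposition~\ref{prop:examples}).
It is automatic when the residue field is uncountable of characteristic zero, so every Noetherian local $\Cbb$-algebra is determined as a ring by its rational Milnor K-theory.
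This includes all Artinian local $\Cbb$-algebras and all germs of complex analytic spaces.
The condition also holds for the local rings of smooth schemes of relative dimension at least two over any Noetherian base.
For fields, it means transcendence degree at least two in characteristic zero, and $[A:A^p] \geq p^2$ in characteristic $p$.
Thus we also recover the main theorem of~\cite{OA2}, and the characteristic zero case of the absolute theorem of~\cite{Top} with two in place of five.

The theorem has limits.
One derivation is not enough (see \S\ref{subsec:examples}), and we do not treat finite residue fields.
Perfect fields of positive characteristic have no nonzero derivations, so the results of~\cite{Top} for such fields are not special cases of ours.
In general, we compare an isomorphism of K-groups with the resulting isomorphism of rings only after applying $\dlog$.

The proof starts from an isomorphism $\phi$ of K-groups and puts $\omega = \dlog \circ\, \phi$.
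The Steinberg relation places $\omega(x+y)$ on the affine line through $\omega(x)$ and $\omega(y)$.
Its barycentric coordinates on that line give a candidate for the image of $y/x$ under a ring homomorphism, and Ceva's theorem shows that this candidate is multiplicative and additive.
However, the coordinates may fail to be units, and then we get a homomorphism only on the integers of a valuation of $A$.
Most of the work goes into constructing this valuation (Section~\ref{sec:local}) and proving that it is trivial (Section~\ref{sec:trivial}).

The idea of using logarithmic differentials in such problems is due to Rovinsky~\cite[Proposition 9]{BT12}, and was developed in~\cite{CP,OA2}.
The configuration in Lemma~\ref{lem:ceva} is essentially the one used there.
Extracting a valuation from the Steinberg relation is in the spirit of the theory of rigid elements~\cite{AEJ} and of commuting pairs, for which see~\cite{BRT} and~\cite[\S 3]{Top}.
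Our proofs do not depend on these works.

\section{Notation and preliminaries}

Rings are commutative.
For a local ring $B$, we write $\mfrak_B$ for the maximal ideal, $\kappa_B$ for the residue field, and $\Omega_B$ for the module of differentials over $\Zbb$.
Note that $B^\times$ generates $B$ additively when $\kappa_B$ is infinite.

\subsection{Compatible isomorphisms}

Fix a coefficient ring $\Lambda$, equal to $\Zbb$, $\Qbb$ or $\Zbb/N$.
For a local $\Lambda$-algebra $B$, put $\Kcal_*(B) := \Lambda \otimes_\Zbb \KM_*(B)$, and denote the product of $\xi, \xi' \in \Kcal_1(B)$ by $\{\xi,\xi'\}$.
We use the same letter for a unit and its image in $\Kcal_1(B)$.
The map $\dlog u = du/u$ extends $\Lambda$-linearly to $\Kcal_1(B) \to \Omega_B$, and
\[ \{\xi,\xi'\} = 0 \quad \Longrightarrow \quad \dlog \xi \wedge \dlog \xi' = 0. \]
A $\Lambda$-linear isomorphism $\phi : \Kcal_1(A) \to \Kcal_1(B)$ is \emph{compatible} if $\{\xi,\xi'\} = 0$ holds exactly when $\{\phi\xi,\phi\xi'\} = 0$.
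The degree one part of an isomorphism of graded rings is compatible.

\subsection{Coverings by cosets}

We will choose elements in general position using the following lemma of Neumann~\cite{Neu}.

\begin{fact}\label{fact:neumann}
No group is a finite union of cosets of subgroups of infinite index.
\end{fact}

The complement of a proper subgroup cannot be covered by finitely many such cosets either, since it covers the whole group together with one of its translates.

\subsection{Frames}

Let $B$ be a local ring with infinite residue field.
A \emph{frame} on $B$ consists of a local ring $R$, a homomorphism $B \to R$ (not necessarily local), and a derivation $D = (D_1,D_2) : B \to R^2$ whose image generates $R^2$ over $R$.
The frame is \emph{flat} if $R$ is faithfully flat over $B$.
So $B$ has two independent derivations if and only if it has a flat frame.
Every prime of $R$ yields a new frame, on replacing $R$ by the residue field at that prime.

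Given a frame, write $\kappa$ for the residue field of $R$, $\kappa_0$ for its prime field, and $M := R \otimes_B \Omega_B$.
A bar denotes reduction modulo $\mfrak_R$.
The derivation $D$ induces a surjective linear map $\bar D : M \to \kappa^2$, and we put
\[ w_B := \bar D \circ \dlog : \Kcal_1(B) \to \kappa^2. \]
For a flat frame, we regard $B$ as a subring of $R$ and $\Omega_B$ as a submodule of $M$.

Call the frame \emph{rational} if the image of $B$ in $\kappa$ is $\Qbb$.
This forces $\kappa_B = \Qbb$.
If the frame is not rational, then the image of $B$ is not contained in $\kappa_0$, because that image is a local ring with the infinite residue field $\kappa_B$.

\begin{lemma}\label{lem:divide}
Let $\eta, \eta' \in M$.
\begin{enumerate}
\item If $\bar D\eta \neq 0$ and $\eta \wedge \eta' = 0$, then $\eta' = \rho\eta$ for a unique $\rho \in R$.
If the frame is flat and $\eta,\eta' \in \Omega_B$, then $\rho \in B$.
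\item If $\bar D\eta$ and $\bar D\eta'$ are linearly independent over $\kappa$, then $\eta$ and $\eta'$ are linearly independent over $R$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1), one of $D_1\eta$, $D_2\eta$ is a unit, so there is a linear form $\lambda : M \to R$ with $\lambda(\eta) = 1$.
Contracting $\eta \wedge \eta'$ with $\lambda$ gives $\eta' = \lambda(\eta')\eta$, and applying $\lambda$ gives uniqueness.
For a flat frame, the map $\Omega_B/B\eta \to M/R\eta$ is injective, which proves the last claim.
In (2), the matrix with columns $D\eta$ and $D\eta'$ is invertible.
\end{proof}

\begin{lemma}\label{lem:index}
For every nonzero linear form $\ell : \kappa^2 \to \kappa$, the group $\ell(w_B(B^\times))$ is infinite.
\end{lemma}
\begin{proof}
The derivation $\delta = \ell \circ \bar D \circ d : B \to \kappa$ is nonzero, so $\delta b \neq 0$ for some unit $b$.
If the group is finite of order $n$, then $\delta$ kills the $n$-th power of every unit.
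Choose infinitely many such powers $c$, with distinct residues in $\kappa_B$, such that $b + c$ is a unit.
Their differences are units, so the elements $\ell(w_B(b+c)) = \delta b/(\bar b+\bar c)$ are distinct.
This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:dim}
If $B$ is Noetherian, has a flat frame, and $\kappa_B = \Qbb$, then $\dim B \geq 2$.
\end{lemma}
\begin{proof}
Suppose that $C$ is a nonzero $\Qbb$-algebra, $\delta$ is a derivation from $C$ to a faithfully flat $C$-algebra, and $\delta c = 1$.
Then $c$ is not nilpotent, since $c^n = 0$ implies $c^{n-1} = 0$.

After subtracting rational constants and changing the basis of $R^2$, we find $b_1,b_2 \in \mfrak_B$ such that $(D_i b_j)$ is the identity matrix.
Apply the observation above to $D_1$, $b_1$ and the localizations of $B$ at its minimal primes.
It shows that $b_1$ lies in no minimal prime.
Next apply it to $b_2$ and the derivation $B/b_1B \to R/b_1R$ induced by $D_2$.
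It shows that $b_1$ lies in some non-maximal prime.
Hence $\dim B \geq 2$.
\end{proof}

\section{The local theory}\label{sec:local}

In this section and the next, $A$ and $B$ are local $\Lambda$-algebras with infinite residue fields, $\phi : \Kcal_1(A) \to \Kcal_1(B)$ is a compatible isomorphism, and $(R,D)$ is a frame on $B$.
Define homomorphisms
\[ \omega := \dlog \circ\, \phi : A^\times \to M, \qquad w := \bar D \circ \omega : A^\times \to \kappa^2. \]

\subsection{Generic units}

Let $L = \ker \ell$ be a line through the origin of $\kappa^2$.
Then $w^{-1}(L)$ has infinite index in $A^\times$.
Otherwise $\ell(w(A^\times))$ would be a finite subgroup of $\kappa$, hence a $\Lambda$-submodule.
It would then contain $\ell(w_B(B^\times))$, contrary to Lemma~\ref{lem:index}.

Call a subset of $A^\times$ \emph{small} if it is covered by finitely many cosets of $1+\mfrak_A$ and of subgroups of the form $w^{-1}(L)$.
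Smallness is preserved by finite unions, translation and inversion.
By Fact~\ref{fact:neumann}, $A^\times$ is not small.
A statement holds for \emph{generic} $t$ in a set if it holds for all $t$ in that set outside some small set.
For example, given $a \in A$ and an affine line in $\kappa^2$, a generic unit $t$ has $a+t \in A^\times$ and $w(t)$ off that line.

If $t$ and $1+t$ are units, then the Steinberg relation for $1/(1+t)$ and $t/(1+t)$ gives
\begin{equation}\label{eq:wedge}
\omega(t) \wedge \omega(1+t) = 0.
\end{equation}
The Steinberg relation for $-t$ and $1+t$ gives $\omega(-t) \wedge \omega(1+t) = 0$.
Subtracting and taking $t$ generic, we find that $w(-1) = 0$.

Call $t \in A^\times$ \emph{admissible} if $1+t \in A^\times$ and $w(t) \neq 0$.
A generic unit is admissible, so every unit is a quotient of two admissible ones.
For admissible $t$, equation~\eqref{eq:wedge} and Lemma~\ref{lem:divide} define $\rho(t) \in R$ by
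\[ \omega(1+t) = \rho(t)\,\omega(t). \]
The inverse of $t$ is admissible, with $\rho(t^{-1}) = 1-\rho(t)$.
Put
\[ \psi(t) := (\rho(t) : 1-\rho(t)) \in \Pbb^1(R). \]
We embed $R$ in $\Pbb^1(R)$ by $a \mapsto (a:1)$, and let $R^\times$ act on $\Pbb^1(R)$ through the first coordinate.
Define three sets of admissible elements:
\[ P := \{t \mid \psi(t) \in R\}, \qquad F := \{t \mid \psi(t) \in R^\times\}, \qquad I := P \smin F. \]
The admissible elements form the disjoint union of $F = F^{-1}$, $I$ and $I^{-1}$.
For $s \in P$, the element $1+\psi(s) = (1-\rho(s))^{-1}$ is a unit.
For $s \in I$, one has $w(1+s) = 0$.

\subsection{Ceva's configuration}

\begin{lemma}\label{lem:ceva}
Let $s \in P$ and $t \in A^\times$.
Assume that $w(t) \notin \kappa \cdot w(s)$, and that $1+t$, $s+t$ and $1+s+t$ are units.
Then $t$, $t/s$ and $t/(1+s)$ are admissible, and the following hold.
\begin{enumerate}
\item $\psi(t/(1+s)) = (1+\psi(s))^{-1} \psi(t)$.
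\item If $s \in F$, then $\psi(t/s) = \psi(s)^{-1}\psi(t)$.
\item If $t^{-1} \in P$, then $s/t \in P$ and $\psi(s/t) = \psi(s)\psi(t^{-1})$.
\end{enumerate}
\end{lemma}
\begin{proof}
Admissibility follows from the hypotheses, since $w(1+s) \in \kappa \cdot w(s)$.
Put $c := \rho(t/(1+s))$.
The factorization $1+s+t = (1+s)(1+t/(1+s))$ gives
\[ \omega(1+s+t) = b\,\omega(s) + c\,\omega(t), \qquad b := (1-c)\rho(s). \]
These coefficients are unique by Lemma~\ref{lem:divide}(2).
Interchanging $s$ and $t$ therefore gives $c = (1-b)\rho(t)$.
Next,
\[ \omega(s+t) = (1-\rho(t/s))\,\omega(s) + \rho(t/s)\,\omega(t). \]
Thus $s+t$ is admissible, and $\omega(1+s+t)$ is a multiple of $\omega(s+t)$.
Comparing coefficients gives $c = (b+c)\rho(t/s)$.
With $a := 1-b-c$, our three equations read
\begin{equation}\label{eq:ceva}
b = a\psi(s), \qquad c(1-\rho(t)) = a\rho(t), \qquad c(1-\rho(t/s)) = b\rho(t/s).
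\end{equation}

Since $a(1+\psi(s)) + c = 1$, the pair $(c,a)$ is unimodular, and so $\psi(t) = (c:a)$.
Also $\psi(t/(1+s)) = (c:1-c) = (c : a(1+\psi(s)))$, which proves (1).
If $s \in F$, then $(c,b)$ is unimodular and $\psi(t/s) = (c:b) = (c:a\psi(s))$, which proves (2).
If $t^{-1} \in P$, then $a = c\psi(t^{-1})$.
Hence $c$ is a unit and $b = c\psi(s)\psi(t^{-1})$, while $\psi(s/t) = (b:c)$ by~\eqref{eq:ceva}.
This proves (3).
\end{proof}

Let $U$ be the subgroup of $A^\times$ generated by $F$ and $1+P$.
If $F$ is nonempty, then $-1 \in U$.
Indeed, for $s \in F$ the element $s' = -(1+s)$ is admissible, and $\bar\rho(s') = \bar\rho(s)^{-1}$ because $w(-1) = 0$.
So $s' \in F$, and $-1 = s'/(1+s)$.

\subsection{Abundance of elements of $F$}

Up to now we have only used that $\phi$ sends Steinberg pairs to pairs with vanishing symbol.
The next lemma uses the same property of $\phi^{-1}$.

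\begin{lemma}\label{lem:symbol}
Suppose that the frame is not rational.
Then $w(F)$ spans $\kappa^2$, and $(A^\times/U) \otimes_\Zbb \kappa_0 = 0$.
\end{lemma}
\begin{proof}
Let $\chi : A^\times \to \kappa_0$ be a homomorphism to the additive group which kills $U$ and $-1$.
We claim that $\chi = 0$.
Consider the alternating pairing
\[ \sigma(x,y) := \chi(x)w(y) - \chi(y)w(x) \in \kappa^2. \]

We first check that $\sigma(x,1-x) = 0$ when $x$ and $1-x$ are units.
This is clear if $w(x) = w(1-x) = 0$, so by symmetry we may assume that $w(x) \neq 0$.
Then $s = -x$ is admissible, and $\sigma(x,1-x) = \sigma(s,1+s)$.
If $s \in F$, then $\chi$ kills both arguments.
If $s \in I$, then both $\chi$ and $w$ kill $1+s$.
If $s^{-1} \in I$, then $\sigma(s,1+s) = \sigma(s,1+s^{-1})$, which vanishes for the same reason.

Thus $\sigma$ factors through $\Kcal_2(A)$.
Extend $\chi$ to $\Kcal_1(A)$ and put $\chi_B := \chi \circ \phi^{-1}$.
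By compatibility, whenever $u$ and $1-u$ are units of $B$, we have
\[ \chi_B(1-u)\,w_B(u) = \chi_B(u)\,w_B(1-u) = \chi_B(u)\,\frac{\bar u}{\bar u-1}\,w_B(u). \]
If $\chi_B(u) \neq 0$ and $w_B(u) \neq 0$, this forces $\bar u \in \kappa_0$.
So the complement of $\ker \chi_B$ in $B^\times$ is covered by the three subgroups
\[ 1+\mfrak_B, \qquad \ker w_B, \qquad \{u \mid \bar u \in \kappa_0\}. \]
The first two have infinite index, and so does the third.
For finite $\kappa_0$, this holds because $B^\times$ has infinite image in $\kappa$.
For $\kappa_0 = \Qbb$, choose a unit $b$ with $\bar b \notin \Qbb$; then infinitely many of the elements $b+n$, $n \in \Zbb$, are units, and these lie in distinct cosets.
By Fact~\ref{fact:neumann} we get $\chi_B = 0$, proving the claim.

The claim says that $U$ and $-1$ span $A^\times \otimes \kappa_0$.
As $w(-1) = 0$, it follows that $w(U)$ spans $\kappa^2$.
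But $w(U)$ lies in the span of $w(F)$, so $w(F)$ spans $\kappa^2$.
In particular $F$ is nonempty, so $-1 \in U$, and the last assertion follows.
\end{proof}

\begin{proposition}\label{prop:large}
If the frame is not rational, then $F$ is not small.
\end{proposition}
\begin{proof}
Assume that $F$ is small, so that $I$ is not small.
Let $t \in F$.
For generic $s \in I$, Lemma~\ref{lem:ceva}(1) shows that $t/(1+s)$ lies in $F$, and this element has the same image under $w$ as $t$.
Put $S := w(F)$.
We have shown:
\begin{itemize}
\item[$(*)$] For each $h \in S$, the set $F \cap w^{-1}(h)$ has infinite image in $\kappa_A$.
\end{itemize}

Let $s \in F$, let $L = \kappa \cdot w(s)$, and let $g$ be one of $\pm w(s)$, $\pm w(1+s)$.
If $h \in S \smin L$, then $h+g \in S$.
To see this, use $(*)$ to choose $t \in F \cap w^{-1}(h)$ avoiding finitely many residue classes.
Then apply Lemma~\ref{lem:ceva}(1) or (2) to $s$ and one of $t$, $ts$, $t(1+s)$.

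Now suppose that $h \in S \cup \{0\}$ lies in $L$, and that $h+g \neq 0$.
Choose $k \in S \smin L$, using Lemma~\ref{lem:symbol}.
The preceding paragraph shows in turn that $h+k$, $h+k+g$ and $h+g$ belong to $S$.
For the last step, note that $h+k+g \notin \kappa \cdot k$.
So $S \cup \{0\}$ is stable under adding any such $g$.
These vectors $g$ generate $w(U)$, and therefore $w(U) \subset S \cup \{0\}$.

Every line through the origin meets $w(U)$ in a subgroup of infinite index.
In characteristic zero this is because $w(U)$ spans $\kappa^2$.
In positive characteristic it is because $w(U) = w(A^\times)$, by Lemma~\ref{lem:symbol}.
By Fact~\ref{fact:neumann}, $S$ is not covered by finitely many affine lines.
Together with $(*)$, this contradicts the smallness of $F$.
\end{proof}

\subsection{The ring homomorphism}\label{subsec:ring}

In this subsection we assume that $F$ is not small.
Let $O$ be the set of $x \in A^\times$ for which there exists $\Psi(x) \in R$ such that
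\[ xt \in P \quad \text{and} \quad \psi(xt) = \Psi(x)\psi(t) \qquad \text{for generic } t \in P. \]
Taking $t \in F$ shows that $\Psi(x)$ is unique.
It also shows, by Lemma~\ref{lem:divide}(1), that $\Psi(x) \in B$ when the frame is flat.
The set $O$ is a monoid, and $\Psi$ is multiplicative.

\begin{lemma}\label{lem:monoid}
The following hold.
\begin{enumerate}
\item For $s \in P$, the elements $s$ and $1+s$ lie in $O$, with $\Psi(s) = \psi(s)$ and $\Psi(1+s) = 1+\psi(s)$.
\item $O \cup O^{-1} = A^\times$, and $U = O \cap O^{-1} = \{x \in O \mid \Psi(x) \in R^\times\}$.
\item Every admissible element of $O$ lies in $P$.
\item $O = A^\times$ if and only if $I$ is empty.
If $I$ is nonempty, then it generates $A^\times$.
\end{enumerate}
\end{lemma}
\begin{proof}
For the assertion about $s$, apply Lemma~\ref{lem:ceva}(3) to $s$ and $t^{-1}$.
Applying Lemma~\ref{lem:ceva}(1) to $s$ and $t(1+s)$, and to $s$ and $t$, shows that $1+s$ and its inverse lie in $O$, with the stated value.
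This proves (1), and also that $U \subset O \cap O^{-1}$.

Given $x \in A^\times$, choose $t \in F$ with $xt$ admissible.
One of $(xt)^{\pm 1}$ lies in $P$, so one of $x^{\pm 1}$ lies in $O$.
If $x \in O \cap O^{-1}$, then $\Psi(x)$ is a unit.
If $x \in O$ and $\Psi(x)$ is a unit, then $xt \in F$ for some $t \in F$, so $x \in U$.
This proves (2).
In particular $I \subset O \smin U$, so $I^{-1}$ does not meet $O$.
This gives (3) and the first part of (4), since $F$ generates $A^\times$ when $I$ is empty.

Finally, let $s \in I$ and $s' \in F$.
For generic $t \in F$, both $st$ and $ss't$ lie in $I$.
So the group generated by $I$ contains $F$, and hence every admissible element.
\end{proof}

Give $R \oplus M$ the ring structure in which $M$ is an ideal of square zero.
Let $A_0$ be the additive subgroup of $A$ generated by $O$, which is a subring.

\begin{proposition}\label{prop:ring}
One has $A_0 \cap A^\times = O$.
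The multiplicative map
\[ \widehat\Psi : O \to R \oplus M, \qquad \widehat\Psi(x) := \Psi(x)(1+\omega(x)), \]
extends to a ring homomorphism $A_0 \to R \oplus M$.
\end{proposition}
\begin{proof}
First let $x \in O$ and $z \in U$, with $x+z \in A^\times$ and $w(x) \neq w(z)$.
Then $s = x/z$ is an admissible element of $O$, so $s \in P$.
We have
\[ \widehat\Psi(1+s) = (1+\psi(s))(1+\rho(s)\omega(s)) = 1 + \widehat\Psi(s). \]
Multiplying by $z$, we obtain
\begin{equation}\label{eq:add}
x+z \in U, \qquad \widehat\Psi(x+z) = \widehat\Psi(x)+\widehat\Psi(z).
\end{equation}
Moreover, $w(x+z) - w(x) = (1-\bar\rho(s))(w(z)-w(x))$ is a nonzero multiple of $w(z)-w(x)$.

Next let $x,y \in O$ with $x+y \in A^\times$, and let $z \in F$ be generic.
Then~\eqref{eq:add} applies to $x$ and $z$.
It also applies to $y$ and $x+z$, because $w(x+z) \neq w(y)$.
This inequality is automatic if $w(x) = w(y)$, and otherwise it holds because $w(z)$ is off the line through $w(x)$ and $w(y)$.
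Thus
\[ x+y+z \in U, \qquad \widehat\Psi(x+y+z) = \widehat\Psi(x)+\widehat\Psi(y)+\widehat\Psi(z). \]
If $x+y \notin O$, then $s = z/(x+y)$ is an admissible element of $O$.
Then $1+s \in U$, and $x+y = (x+y+z)/(1+s) \in U$, which is absurd.
So $x+y \in O$.
Applying~\eqref{eq:add} to $x+y$ and $z$ now gives $\widehat\Psi(x+y) = \widehat\Psi(x)+\widehat\Psi(y)$.

As $-1 \in O$, any $a \in A_0$ is a sum $x_1+\dots+x_n$ of elements of $O$.
For generic $z \in F$, all the partial sums $z+x_1+\dots+x_j$ are units.
By induction,
\[ a+z \in O, \qquad \widehat\Psi(a+z)-\widehat\Psi(z) = \widehat\Psi(x_1)+\dots+\widehat\Psi(x_n). \]
The same $z$ can be used for two presentations of $a$, so the right side depends only on $a$.
This defines the required ring homomorphism.
If $a$ is a unit, then $a = (a+z)+(-z) \in O$.
\end{proof}

When $O = A^\times$ we have $A_0 = A$.
The proposition then gives a ring homomorphism $\Psi : A \to R$ and a derivation $A \to M$ along $\Psi$.
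Equivalently, we have a $\Psi$-semilinear map
\begin{equation}\label{eq:theta}
\theta : \Omega_A \to M, \qquad \theta(\dlog x) = \omega(x) \quad (x \in A^\times).
\end{equation}

\section{Triviality of the valuation}\label{sec:trivial}

We keep the notation of Section~\ref{sec:local}.
By Lemma~\ref{lem:monoid}, the monoid $O$ makes $A^\times/U$ a totally ordered group.
We will show that this group is trivial in the situation of the Main Theorem.

\subsection{Characteristic zero}

\begin{lemma}\label{lem:charzero}
If the frame is not rational and $\kappa$ has characteristic zero, then $I$ is empty and $O = A^\times$.
\end{lemma}
\begin{proof}
By Proposition~\ref{prop:large}, the results of \S\ref{subsec:ring} apply.
By Lemma~\ref{lem:symbol}, the group $A^\times/U$ is torsion.
So for $x \in O$, some power of $\Psi(x)$ is a unit, and $x \in U$.
Now use Lemma~\ref{lem:monoid}.
\end{proof}

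\subsection{Units with vanishing differential}

In characteristic $p$, Lemma~\ref{lem:symbol} says only that $A^\times/U$ is $p$-divisible.
We need the following weak substitute for~\eqref{eq:theta}.

\begin{lemma}\label{lem:closed}
Suppose that the frame is not rational.
Assume either that $\kappa$ has characteristic zero, or that its characteristic $p$ is nilpotent in $A$.
If $u \in A^\times$ satisfies $du = 0$ in $\Omega_A$, then $w(u) = 0$.
\end{lemma}
\begin{proof}
If $O = A^\times$, this follows from~\eqref{eq:theta}.
By Lemma~\ref{lem:charzero}, we may therefore assume that $\kappa$ has characteristic $p$ and that $\Gamma := A^\times/U$ is nontrivial.
Write $\Gamma$ additively, and let $v : A^\times \to \Gamma$ be the projection, so that $O = \{v \geq 0\}$.
For $\gamma = v(x)$, put $A_\gamma := xA_0$.
These additive groups form a decreasing chain, with $A_\gamma A_{\gamma'} \subset A_{\gamma+\gamma'}$.
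By Proposition~\ref{prop:ring}, a unit $y$ lies in $A_\gamma$ if and only if $v(y) \geq \gamma$.
The intersection $\qfrak := \bigcap_\gamma A_\gamma$ is stable under multiplication by units and does not contain $1$, so it is a proper ideal of $A$.

Let $a \in A \smin \qfrak$, say $a \notin A_\gamma$.
Since $U$ has infinite image in $\kappa_A$, there is a unit $\pi$ with $v(\pi) = \gamma$ such that $x = a-\pi$ is a unit.
Then $x \notin A_\gamma$, so
\begin{equation}\label{eq:lead}
a = x+\pi, \qquad x,\pi \in A^\times, \qquad v(x) < v(\pi).
\end{equation}
It follows that $v(x)$ is the largest $\gamma'$ with $a \in A_{\gamma'}$.
We denote this element by $v(a)$, and put $v = \infty$ on $\qfrak$.
The ultrametric inequality for $v$ is clear, and~\eqref{eq:lead} shows that $v(aa') = v(a)+v(a')$.
Hence $\qfrak$ is prime, and $v$ induces a valuation of the field $E := \Frac(A/\qfrak)$.

The field $E$ has characteristic $p$, and $du = 0$ in $\Omega_E$.
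Therefore $u = z^p$ for some $z \in E$.
Apply~\eqref{eq:lead} to a numerator and a denominator of $z$.
We find $y \in A^\times$ with $v(z/y-1) > 0$, so that $v(u/y^p-1) > 0$.
In other words, $u/y^p \in 1+\pi A_0$ for some $\pi \in O \smin U$.
The ring homomorphism $A_0 \to \kappa \oplus \kappa^2$ induced by $\widehat\Psi$ and $\bar D$ kills $\pi$, as $\Psi(\pi) \in \mfrak_R$.
So it sends $u/y^p \in O$ to $1$, which gives $w(u/y^p) = 0$.
Thus $w(u) = p \cdot w(y) = 0$.
\end{proof}

\subsection{Flat frames}

The next statement is the main step of the proof.

\begin{theorem}\label{thm:trivial}
Suppose that $A$ and $B$ are Noetherian, that $(R,D)$ is flat, and that $A$ also has a flat frame.
Then $I$ is empty.
Consequently there are a ring homomorphism $\Psi : A \to B$ and a $\Psi$-semilinear map $\theta : \Omega_A \to \Omega_B$ with
\[ \theta(\dlog \xi) = \dlog \phi(\xi) \qquad \text{for all } \xi \in \Kcal_1(A). \]
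\end{theorem}
\begin{proof}
If $I$ is empty, then $F$ contains every admissible element.
So $F$ is not small, and $O = A^\times$.
The consequence then follows from~\eqref{eq:theta}, since $\Psi(A^\times) \subset B$ and $\omega(A^\times) \subset \Omega_B$.
It remains to prove that $I$ is empty.
If $\kappa_B$ has characteristic zero and $\kappa_B \neq \Qbb$, this is Lemma~\ref{lem:charzero}.

Suppose that $\kappa_B = \Qbb$, and let $t$ be admissible.
Each non-maximal prime of $B$ lies under a prime of $R$, and the frame given by the residue field of that prime is not rational.
The element $t$ is admissible for this frame too.
By Lemma~\ref{lem:charzero}, the element $\rho(t)(1-\rho(t))$ of $B$ therefore lies in no non-maximal prime.
By Lemma~\ref{lem:dim} and Krull's principal ideal theorem, it is a unit.
So $t \in F$, as required.

Suppose now that $\kappa_B$ has characteristic $p > 0$, so that $\Lambda \neq \Qbb$.
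Assume for a contradiction that $I$ is nonempty, and let $t \in I$.
By Lemma~\ref{lem:symbol}, for every $n$ we can write $t = u z^{p^n}$ with $u \in U$.
Since $t^{-1} \notin O$, we have $z \in O \smin U$, so $\Psi(z) \in \mfrak_B$.
Hence $\psi(t) = \Psi(t) \in \mfrak_B^{p^n}$ for every $n$.
Krull's intersection theorem gives $\psi(t) = 0$, and therefore
\begin{equation}\label{eq:closed}
\dlog \phi(1+t) = 0 \quad \text{in } \Omega_B \qquad (t \in I).
\end{equation}

Choose a flat frame $(R',D')$ on $A$, with associated map $w_A$.
Since $I$ generates $A^\times$ by Lemma~\ref{lem:monoid}(4), there are $t_1,t_2 \in I$ such that $w_A(t_1)$ and $w_A(t_2)$ are linearly independent.
Put $x_j := 1+t_j$.
As $\dlog x_j$ is a unit multiple of $\dlog t_j$, the matrix $(D'_i x_j/x_j)$ is invertible over $R'$.
Represent $\phi(x_j)$ by $u_j \in B^\times$.
By~\eqref{eq:closed}, we have $du_j = 0$.

We now choose a prime of $R'$, with residue field $k$, such that the frame $(k,D')$ on $A$ is not rational.
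If $\kappa_A = \Qbb$, take a prime over a non-maximal prime of $A$, which exists by Lemma~\ref{lem:dim}.
Otherwise any prime will do, and we take $k$ of characteristic zero if possible.
If this is not possible, then $R' \otimes \Qbb = 0$, so the characteristic $l$ of $k$ is nilpotent in $A$.
In that case the ring homomorphism of Proposition~\ref{prop:ring} shows that $l$ is nilpotent in $R$, and hence in $B$.

In either case, Lemma~\ref{lem:closed} applies to $\phi^{-1}$ and the frame $(k,D')$, with the roles of $A$ and $B$ interchanged.
Applied to $u_j$, it shows that $D'x_j/x_j$ vanishes in $k^2$.
This contradicts the invertibility of the matrix above.
\end{proof}

\section{Main results}

We first treat local rings in general, then domains, and then schemes.
The last subsection gives examples.

\subsection{The local case}

\begin{theorem}\label{thm:main}
Let $\Lambda$ be $\Zbb$, $\Qbb$ or $\Zbb/N$.
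Let $A$ and $B$ be Noetherian local $\Lambda$-algebras with infinite residue fields, each having two independent derivations.
For every compatible isomorphism $\phi : \Kcal_1(A) \to \Kcal_1(B)$, there is a unique pair consisting of a ring isomorphism $\Phi : A \to B$ and a unit $r \in B^\times$ such that
\[ \dlog \phi(x) = r \cdot \dlog \Phi(x) \qquad \text{for all } x \in A^\times. \]
Moreover, $dr = 0$.
\end{theorem}
\begin{proof}
Fix flat frames on $A$ and $B$.
Call a unit of either ring \emph{regular} if it is admissible for the identity isomorphism of that ring.
Regular units generate the unit group, and $\dlog x$ has zero annihilator when $x$ is regular.

Apply Theorem~\ref{thm:trivial} to $\phi$ and to $\phi^{-1}$, obtaining $(\Psi,\theta)$ and $(\Psi',\theta')$.
The map $\theta'\theta$ is semilinear with respect to $\alpha := \Psi'\Psi$, and it fixes every form $\dlog x$.
For regular $x \in A^\times$, apply it to the identity
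\begin{equation}\label{eq:log}
\dlog(1+x) = \frac{x}{1+x}\,\dlog x.
\end{equation}
We find that $\alpha$ fixes $x/(1+x)$, and hence fixes $x$.
So $\alpha$ is the identity.
By symmetry, $\Phi := \Psi$ is an isomorphism.

Identify $A$ with $B$ by means of $\Phi$.
Then $\theta$ is a surjective $B$-linear endomorphism of $\Omega_B$ which sends each form $\dlog x$ to a closed form.
Let $x$ be regular and put $\eta := \theta(\dlog x)$.
By~\eqref{eq:log}, both $\eta$ and $x\eta/(1+x)$ are closed, so $dx \wedge \eta = 0$.
By Lemma~\ref{lem:divide}, we have $\eta = r(x)\dlog x$ for some $r(x) \in B$.

If $x$, $y$ and $xy$ are regular and $w_B(x)$, $w_B(y)$ are independent, then Lemma~\ref{lem:divide}(2) gives $r(x) = r(xy) = r(y)$.
Comparing two regular units with a generic third one shows that $r = r(x)$ does not depend on $x$.
Thus $\theta$ is multiplication by $r$.
Since $\theta$ is surjective and $\bar D \neq 0$, the element $r$ is a unit.
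For regular $x$, the form $r \dlog x$ is closed, so $dr \wedge \dlog x = 0$ and $dr$ is a multiple of $\dlog x$.
Using two regular units with independent images under $w_B$, we get $dr = 0$.

For uniqueness, note that any pair $(\Phi,r)$ as in the statement satisfies
\begin{equation}\label{eq:formula}
\dlog\phi(1+t) = \Phi\Big(\frac{t}{1+t}\Big)\,\dlog\phi(t)
\end{equation}
whenever $t$ and $1+t$ are units of $A$.
This determines $\Phi$ on the admissible elements, and hence on $A$.
The unit $r$ is then determined by any $x$ such that $\Phi(x)$ is regular.
\end{proof}

The Main Theorem follows at once.

\subsection{The case of domains}

For domains, the unit $r$ is an ordinary scalar.

\begin{theorem}\label{thm:domains}
In the situation of Theorem~\ref{thm:main}, assume that $B$ is a domain.
Then $r$ lies in the prime field of $\Frac(B)$.
Furthermore:
\begin{enumerate}
\item If $\Lambda = \Qbb$, then $\phi = r\Phi$ modulo the subspace of $\Kcal_1(B)$ spanned by the units that are algebraic over $\Qbb$.
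\item If $\Lambda = \Fbb_p$ and $B$ is normal, then $\phi = r\Phi$.
In particular, the group of compatible automorphisms of $\Kcal_1(B)$ is $\Fbb_p^\times \times \operatorname{Aut}(B)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Put $E := \Frac(B)$, and choose a regular unit $x$ of $B$.
Then $dx \neq 0$ in $\Omega_E$, and $r \dlog x = \lambda \dlog y$ for some $\lambda \in \Lambda$ and $y \in B^\times$.

In characteristic zero, $r$ is algebraic over $\Qbb$ and $x$ is transcendental.
The identity holds already over the subfield $\Qbb(r,x,y)$.
Take its residue at a divisorial valuation $v$ of this subfield over $\Qbb$ with $v(x) \neq 0$.
This gives $r\,v(x) = \lambda\,v(y)$, so $r \in \Qbb$.

In characteristic $p$, we have $r = c^p$ for some $c \in E$.
The Cartier operator fixes $\lambda\dlog y$ and sends $c^p\dlog x$ to $c \dlog x$.
So $c^p = c$, and $r \in \Fbb_p$.

Finally, the kernel of $d$ on $E$ consists of the algebraic numbers in characteristic zero, and of the $p$-th powers in characteristic $p$.
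This gives (1).
It also gives (2), since a unit of a normal domain which is a $p$-th power in $E$ is the $p$-th power of a unit.
\end{proof}

\subsection{The case of schemes}

For a $\Lambda$-scheme $X$, let $\Kcal_{*,X}$ be the Zariski sheaf associated with $V \mapsto \Lambda \otimes \KM_*(\Ocal_X(V))$.
Its stalks are the rings $\Kcal_*(\Ocal_{X,x})$.

\begin{theorem}\label{thm:schemes}
Let $X$ and $Y$ be locally Noetherian $\Lambda$-schemes, all of whose local rings have infinite residue field and two independent derivations.
Let $f : X \to Y$ be a homeomorphism, and let $\phi : f^{-1}\Kcal_{*,Y} \to \Kcal_{*,X}$ be an isomorphism of sheaves of graded rings.
Then the isomorphisms $\Phi_x : \Ocal_{Y,f(x)} \to \Ocal_{X,x}$ of Theorem~\ref{thm:main} make $f$ an isomorphism of schemes.
\end{theorem}
\begin{proof}
Let $a$ be a section of $\Ocal_Y$ near $f(x)$.
We must show that $x' \mapsto \Phi_{x'}(a)$ is a section of $\Ocal_X$ near $x$.
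The germs $a$ with this property form a subring of $\Ocal_{Y,f(x)}$ that is closed under inverting units.
So it suffices to treat $a = t/(1+t)$, where the germ of $t$ is admissible.

Let $b$ be a section near $x$ with germ $\Phi_x(a)$.
By~\eqref{eq:formula}, the identity $\dlog\phi(1+t) = b\dlog\phi(t)$ holds in $\Omega_X$ at $x$, and hence near $x$.
The annihilator of $\dlog\phi(t)$ is a coherent ideal whose stalk at $x$ is zero, so it vanishes near $x$.
Applying~\eqref{eq:formula} at nearby points $x'$ now gives $\Phi_{x'}(a) = b_{x'}$.
\end{proof}

\subsection{Examples}\label{subsec:examples}

\begin{proposition}\label{prop:examples}
A Noetherian local ring $B$ has two independent derivations in each of the following cases.
\begin{enumerate}
\item $B$ is a local ring of a smooth scheme of relative dimension at least two over some base, or the completion of such a Noetherian local ring.
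\item $B$ contains a field, and $\Omega_{\kappa_B}$ has uncountable dimension over $\kappa_B$.
This holds whenever $\kappa_B$ is uncountable of characteristic zero.
\item $B$ is regular, contains $\Qbb$, and $\dim B + \operatorname{trdeg}(\kappa_B|\Qbb) \geq 2$.
\item $B$ is a field with $\dim_B \Omega_B \geq 2$.
\end{enumerate}
\end{proposition}
\begin{proof}
In (1), take the derivations dual to two \'etale coordinates, and extend them by continuity in the complete case.
Case (4) is clear.

In (2) and (3), take for $R$ the completion of $B$.
By Cohen's structure theorem~\cite[\S\S 28--29]{Mat}, we have $R = \kappa_B[[x_1,\dots,x_n]]/J$.
Derivations of $\kappa_B$ act on power series through their coefficients.
In (2), a finite set of generators of $J$ involves only countably many coefficients.
So there are two linearly independent derivations of $\kappa_B$ that kill all of these coefficients.
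They preserve $J$, and induce derivations $B \to R$ that are independent modulo $\mfrak_R$.
In (3), we may take $J = 0$, with $x_1,\dots,x_n$ a regular system of parameters of $B$.
We then choose two derivations from among the $\partial/\partial x_i$ and the derivations of $\kappa_B$ dual to a transcendence basis.
\end{proof}

In particular, Theorem~\ref{thm:schemes} applies to all locally Noetherian $\Cbb$-schemes.
It also applies to all smooth schemes of relative dimension at least two over $\overline{\Fbb}_p$, over $W_n(\overline{\Fbb}_p)$, or over $W(\overline{\Fbb}_p)$.

The number two cannot be lowered.
Take $\Lambda = \Fbb_p$, and let $E$ be the function field of any curve over $\overline{\Fbb}_p$.
Then $\Omega_E$ has dimension one, and $\Kcal_1(E)$ has countably infinite dimension.
The Bloch--Gabber--Kato theorem~\cite[Theorem 2.1]{BK} embeds $\Kcal_n(E)$ in $\bigwedge^n \Omega_E$, so $\Kcal_n(E) = 0$ for $n \geq 2$.
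All these fields therefore have isomorphic graded rings $\Kcal_*$, whatever the genus of the curve.

\end{document}
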